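\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde O}
\renewcommand{\phi}{\varphi}

\title{Tardos's Framework for Submodular Flows:\\
Faster Strongly Polynomial Algorithms via Approximate Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The submodular flow problem of Edmonds and Giles (1977) generalizes minimum-cost flow and weighted polymatroid intersection. Fleischer and Iwata (STOC '00) solved it in strongly polynomial time with $\tO(n^7)$ evaluations of the submodular function, matching the bound then known for submodular function minimization (SFM). The bound for SFM has since fallen to $O(n^2\log n)$ (Ene and Nguyen '26). To our knowledge, no comparable strongly polynomial bound has been obtained for submodular flows.

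We give a strongly polynomial algorithm that finds optimal primal and dual solutions with $O(n^3\log^2 n)$ evaluations, for arbitrary real costs, capacities and function values. A feasible submodular flow, and hence a common base of two polymatroids, can be found with $O(n^2\log n)$ evaluations in expectation, as many as SFM currently takes. For integer costs bounded by $C$, an expected $O(n^2\log(nC))$ evaluations suffice for optimization, regardless of the capacities and the function values.

Our method follows the approach of Dadush, Natura and V\'egh (FOCS '20) to linear programming, in which proximity theorems turn solutions of inverse polynomial accuracy into exact ones. Each round solves an ordinary minimum-cost flow relaxation and then locates an optimal potential approximately. This reveals a new set that is tight for all optimal flows, so $O(n)$ rounds suffice however many arcs there are.
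\end{abstract}

\section{Introduction}

We study the \emph{minimum-cost submodular flow} problem
\begin{equation}\label{eq:SF}\tag{SF}
\min\ \pr{c}{\phi}\quad\text{s.t.}\quad \partial\phi\in B(f),\quad \ell\le\phi\le u .
\end{equation}
The input is a digraph $G=(V,E)$ with $n\ge2$ nodes and $m\geq1$ arcs, vectors $c,\ell,u\in\R^E$ with $\ell\le u$, and a submodular function $f:2^V\to\R$ with $f(\emptyset)=f(V)=0$, given by an evaluation oracle. We write $\partial\phi(v)$ for the inflow minus the outflow at $v$, and
\[
B(f)=\{y\in\R^V:\ y(S)\le f(S)\ \ \forall S\subseteq V,\ \ y(V)=0\}
\]
for the base polytope. Parallel arcs are allowed, and we assume $m=n^{O(1)}$ to simplify logarithmic factors. The dual variables form a vector $x\in\R^V$, called a \emph{potential}.

The problem is due to Edmonds and Giles~\cite{EG77} and is one of the central models of combinatorial optimization; see~\cite{Fuj05}. If $f$ is modular, it is the minimum-cost flow problem. If $G$ is a perfect matching and $f$ is a direct sum over the tails and the heads, it is weighted polymatroid intersection. Already deciding feasibility amounts to testing whether a submodular function is nonnegative.

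\paragraph{Strongly polynomial algorithms}
The first polynomial algorithm for \eqref{eq:SF} used the ellipsoid method~\cite{GLS81}. Frank and Tardos~\cite{FT87} obtained a strongly polynomial one by preprocessing the costs for the scaling algorithm of Cunningham and Frank~\cite{CF85}. Fujishige, R\"ock and Zimmermann~\cite{FRZ89} carried over Tardos's cost rounding technique~\cite{Tar85} and reached $O(n^6h\log n)$ time. Here $h$ is the time needed for an exchange capacity, which in general is an instance of submodular function minimization (SFM). Later algorithms attained the same strongly polynomial bound by other means~\cite{IMS00,FIM02}. Fleischer and Iwata~\cite{FI00} worked with the evaluation oracle directly. They solved \eqref{eq:SF} with $\tO(n^7)$ evaluations, in line with the SFM algorithms of that time~\cite{IFF01}.

\paragraph{Cutting plane methods}
SFM has become much faster since then. Lee, Sidford and Wong~\cite{LSW15} gave a strongly polynomial algorithm with $O(n^3\log^2n)$ evaluations. After further improvements~\cite{Jia22,JLSZ24}, Ene and Nguyen~\cite{EN26} reached $O(n^2\log n)$. For submodular flows, \cite{LSW15} gives only the weakly polynomial bound of $O(n^2\log(nCU))$ evaluations for integer data, where $C$ bounds the costs and $U$ the capacities and function values. Using~\cite{EN26} for exchange capacities in the older algorithms gives $\tO(n^8)$ evaluations. The recent strongly polynomial algorithms for general linear programming (see~\cite{LTF26}) are stated for explicit constraint matrices, whereas \eqref{eq:SF} has $2^n$ constraints. This leaves the question of whether the progress on SFM extends to strongly polynomial algorithms for submodular flows.

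\paragraph{Exact solutions from approximate ones}
Dadush, Natura and V\'egh~\cite{DNV20} showed that Tardos's framework for linear programming~\cite{Tar86} can be run with an approximate solver. For well-conditioned matrices, proximity theorems keep the required accuracy inverse polynomial, and a rank argument bounds the number of calls. We use this idea for \eqref{eq:SF}. Their results do not apply directly, since they need an explicit matrix with small circuit imbalances. We therefore work with potentials, which have only $n$ coordinates and satisfy a proximity theorem of their own.

\subsection{Our Contributions}

We count oracle evaluations separately from arithmetic operations and comparisons. On rational input, all numbers in our algorithms have polynomial size. The notation $\tO$ hides powers of $\log n$, and $\omega>2$ is any admissible exponent for matrix multiplication. All our algorithms return correct answers on every run, and the flow they return is integral if $\ell$, $u$ and $f$ are.

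\begin{theorem}[Feasibility and integer costs]\label{thm:feas}
\leavevmode
\begin{enumerate}[(i)]
\item One can find a feasible solution to \eqref{eq:SF}, or a set certifying infeasibility, with an expected $O(n^2\log n)$ evaluations and $\tO(n^{\omega+1}+nm)$ operations.
\item If \eqref{eq:SF} is feasible and $c\in\Z^E$ satisfies $\|c\|_\infty\le C$ with $C\geq 1$, then one can find an optimal flow and an optimal potential with an expected $O(n^2\log(nC))$ evaluations and $(n^{\omega+1}+nm)\log^{O(1)}(nC)$ operations.
\end{enumerate}
\end{theorem}

Our main result concerns arbitrary real costs.

\begin{theorem}[Optimization]\label{thm:opt}
Assume that \eqref{eq:SF} is feasible.
\begin{enumerate}[(i)]
\item One can find an optimal flow and an optimal potential with $O(n^3\log^2n)$ evaluations in the worst case and an expected $\tO(n^{\omega+2}+nm^2)$ operations.
\item The same number of evaluations suffices for a deterministic strongly polynomial algorithm.
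\end{enumerate}
\end{theorem}

Theorem~\ref{thm:opt} improves the $\tO(n^7)$ bound by a factor of about $n^4$. Theorem~\ref{thm:feas}(i) constructs a flow within the number of evaluations currently needed to decide whether one exists; fixing $\partial\phi$ one node at a time would take $n$ calls to SFM. Part (ii) removes $U$ from the oracle bound of~\cite{LSW15}, at the price of a larger power of $n$ in the number of operations. For real costs, a factor $n\log n$ still separates our bound from that for SFM, and we do not know whether it can be removed.

\paragraph{Overview of the approach}
We maintain a chain of sets that are tight for all optimal flows. The chain partitions $V$ into \emph{blocks}. Contracting the blocks gives an ordinary minimum-cost flow problem, which we solve exactly. Its optimal potential $p$ is constant on each block. If $p$ is not optimal for the submodular problem, consider the least optimal potential above $p$. We show that \emph{every} nontrivial level set of the difference splits a block. It is therefore enough to know the difference up to relative error $1/(8n)$. Its norm is within a factor $n$ of some reduced cost, so binary search finds the right scale. At this scale we round the costs to integers of size $O(n^3)$ and apply proximity.

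The rounded dual objective is convex and affine on the simplices of the standard triangulation of $\R^n$. We minimize such a function exactly with $O(n\log n)$ subgradients, whatever its values are. The reason is that a query point well inside a simplex yields a cut that the minimizer satisfies with a margin. If the search region contains no such point near its center, then the region is thin in some direction $e_i-e_j$, and the corresponding difference of the minimizer can be read off.

\paragraph{Comparison to earlier techniques}
Cost rounding and proximity for submodular flows appear in~\cite{FRZ89}. That algorithm solves $O(n^2)$ rounded instances, so even with Theorem~\ref{thm:feas} as a subroutine it would give only $\tO(n^4)$ evaluations. The flow relaxation and the search for the scale are what reduce the number of rounds to $O(n)$. The inequalities in Section~\ref{sec:prox} are in the style of~\cite{CGST86} and of Murota's theory of L-convex functions~\cite{Mur03}.

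Exploiting the thin directions of a cutting plane method to find integer minimizers is Jiang's idea~\cite{Jia22}. Ene and Nguyen~\cite{EN26} run a single barrier method throughout and draw their deductions from the framework of~\cite{IFF01}. Our solver extends their oracle bound from the unit cube to larger boxes; for SFM itself we claim nothing new. We use Vaidya's volumetric barrier~\cite{Vai96} with an added logarithmic term, as in~\cite{LSW15}. Measuring each slack against that of the minimizer is taken from the revised version of~\cite{JLSZ24}.

\subsection{Organization}
Section~\ref{sec:prelim} recalls duality and the faces of base polytopes. Section~\ref{sec:prox} proves the proximity results, and Section~\ref{sec:solver} states the solver. Theorems~\ref{thm:feas} and~\ref{thm:opt} are proved in Sections~\ref{sec:feas} and~\ref{sec:opt}. The solver is implemented in Section~\ref{sec:impl}.

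\section{Preliminaries}\label{sec:prelim}

We write $\1_S$ for the indicator vector of $S$, and $\|v\|_M=\sqrt{v^\top Mv}$ for positive definite $M$. The \emph{upper level sets} of $x\in\R^V$ are the sets $\{i:x_i>\theta\}$. For an arc $e$ from $i$ to $j$, let $\Delta_ex=x_j-x_i$. The \emph{reduced cost} of $e$ is $c^x_e=c_e+\Delta_ex$. Note that $\pr{x}{\partial\phi}=\sum_e\phi_e\Delta_ex$. Standard facts on submodular functions can be found in~\cite{Fuj05}.

\paragraph{The Lov\'asz extension}
We let
\begin{equation}\label{eq:lovasz}
\hat f(x)=\max_{y\in B(f)}\pr{x}{y}=\int_{-\infty}^{\infty}f(\{i:x_i>\theta\})\,d\theta .
\end{equation}
The maximum is attained by the \emph{greedy vector}, which lists the marginal values of $f$ along an ordering of $V$ by nonincreasing $x$. It takes $n$ evaluations to compute and is a subgradient of $\hat f$ at $x$. A set $S$ is \emph{tight} for $y\in B(f)$ if $y(S)=f(S)$. Tight sets are closed under union and intersection. By \eqref{eq:lovasz}, $y$ attains the maximum if and only if all upper level sets of $x$ are tight for $y$.

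\paragraph{Duality}
With $\psi_e(s)=\max\{-\ell_es,-u_es\}$, the dual objective is
\[
F_c(x)=\hat f(x)+\sum_{e\in E}\psi_e(c_e^x).
\]
It is convex, piecewise linear, and invariant under adding multiples of $\1$ to $x$. Both $\hat f$ and $F_c$ are submodular on the lattice $\R^V$; that is, $F_c(x\vee x')+F_c(x\wedge x')\le F_c(x)+F_c(x')$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. A subgradient of $F_c$ takes one greedy vector and $O(m+n\log n)$ operations. Dualizing the constraint $\partial\phi=y$, $y\in B(f)$, gives the following.

\begin{proposition}\label{prop:dual}
The problem \eqref{eq:SF} is feasible if and only if $F_0\ge0$. In that case $F_c$ attains its minimum. A feasible flow $\phi$ and a potential $x$ are both optimal if and only if
\begin{enumerate}[(a)]
\item $\phi_e=\ell_e$ whenever $c^x_e>0$, and $\phi_e=u_e$ whenever $c_e^x<0$; and
\item every upper level set of $x$ is tight for $\partial\phi$.
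\end{enumerate}
\end{proposition}

\paragraph{Faces}
Let $\cB=(B_1,\dots,B_r)$ be an ordered partition of $V$ into \emph{blocks}, and let $U_k=B_1\cup\dots\cup B_k$. The function
\[
f_\cB(S)=\sum_{k=1}^r\big(f(U_{k-1}\cup(S\cap B_k))-f(U_{k-1})\big)
\]
is submodular, and $B(f_\cB)$ is the face of $B(f)$ on which all $U_k$ are tight. A greedy vector of $f_\cB$ is the greedy vector of $f$ for an ordering that lists the blocks in turn. Hence it also takes $n$ evaluations. All statements below apply to instances in which $f_\cB$ replaces $f$.

\paragraph{Recovering a flow}
Call $x$ \emph{decisive} for $c$ if the arcs with $c^x_e=0$ form a forest after all nodes with equal values of $x$ are identified. Loops and parallel arcs count as cycles. Call $c$ \emph{generic} if no nontrivial $\{0,\pm1\}$-combination of its entries vanishes. If $c$ is generic, then every $x$ is decisive, since the signed sum of the costs along such a cycle would be zero.

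\begin{lemma}\label{lem:decode}
Given a decisive optimal potential $x$, an optimal flow can be computed with $n$ evaluations and $O(m+n\log n)$ operations. It is integral if $\ell$, $u$ and $f$ are.
\end{lemma}
\begin{proof}
Let $\phi$ be an optimal flow. Proposition~\ref{prop:dual}(a) gives $\phi_e$ whenever $c^x_e\ne0$. By (b), the greedy vector at $x$ gives $\partial\phi(Z)$ for each class $Z$ of nodes with equal $x$-value. The remaining arcs form a forest on these classes. Their flow values are found by repeatedly removing a leaf, using only additions and subtractions.
\end{proof}

\section{Proximity of optimal potentials}\label{sec:prox}

Our proximity statements rest on one exchange inequality.

\begin{lemma}\label{lem:exchange}
Let $x,x'\in\R^V$, $c,c'\in\R^E$, $S\subseteq V$ and $\eps>0$, and put $d=x-x'$. If $d_i-d_j\ge\eps+\|c-c'\|_\infty$ for all $i\in S$ and $j\notin S$, then
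\[
F_c(x-\eps\1_S)+F_{c'}(x'+\eps\1_S)\le F_c(x)+F_{c'}(x').
\]
\end{lemma}
\begin{proof}
We compare the two sides term by term. If $e$ enters $S$, then $c^x_e-(c')^{x'}_e\ge\eps$, and the two reduced costs move toward each other by $\eps$. By convexity, the sum of their $\psi_e$-values does not increase. Arcs leaving $S$ are symmetric, and the other arcs are unaffected.

For $\hat f$, let $\Gamma(w)=\hat f(w+\eps\1_S)-\hat f(w)$. By submodularity, $\Gamma$ is nonincreasing in the coordinates outside $S$. Since also $\Gamma(w)=\hat f(w-\eps\1_{V\setminus S})-\hat f(w)$, it is nondecreasing in the coordinates in $S$. After adding a multiple of $\1$, which does not change $\Gamma$, the vector $x-\eps\1_S$ is at least $x'$ on $S$ and at most $x'$ elsewhere. Thus $\Gamma(x')\le\Gamma(x-\eps\1_S)$, as required.
\end{proof}

The minimizers of $F_c$ over $[0,R]^V$ form a closed nonempty set that is closed under $\wedge$. So there is a coordinatewise \emph{least} one, denoted $x(c,R)$. For feasible instances, let $x(c)=x(c,\infty)$ be the least nonnegative minimizer. By translation invariance, $x(c)$ is an optimal potential and its smallest coordinate is $0$. Moreover,
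\begin{equation}\label{eq:box}
\|x(c)\|_\infty\le R\quad\text{or}\quad\|x(c,R)\|_\infty<R\qquad\Longrightarrow\qquad x(c,R)=x(c).
\end{equation}
The first case is immediate. In the second, $x(c,R)$ is a local and hence a global minimizer over $\R_+^V$. So $x(c)\le x(c,R)$, and the first case applies.

\begin{theorem}[Proximity]\label{thm:prox}
For all $c,c'\in\R^E$ and $R>0$,
\[
\|x(c,R)-x(c',R)\|_\infty\le n\|c-c'\|_\infty .
\]
For feasible instances this also holds with $R=\infty$.
\end{theorem}
\begin{proof}
Let $x=x(c,R)$, $x'=x(c',R)$, $d=x-x'$ and $\alpha=\|c-c'\|_\infty$. Suppose that $\max_id_i>n\alpha$. Among $0$ and the positive entries of $d$, two consecutive values then differ by more than $\alpha$. Let $S$ be the set of nodes above this gap. On $S$ we have $x>x'$, so $x-\eps\1_S$ and $x'+\eps\1_S$ lie in the box for small $\eps>0$. Lemma~\ref{lem:exchange} and the optimality of $x'$ give $F_c(x-\eps\1_S)\le F_c(x)$. This contradicts the choice of $x$ as the least minimizer. The bound on $-d$ is symmetric.
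\end{proof}

The next lemma describes the gaps between the values of $x(c)$. Part (i) will determine the scale, and part (ii) will guarantee progress.

\begin{lemma}\label{lem:gap}
Assume that the instance is feasible. Let $x=x(c)$, let $\theta<\theta'$ be consecutive values among the coordinates of $x$, and let $S=\{i:x_i\ge\theta'\}$.
\begin{enumerate}[(i)]
\item Some arc $e$ satisfies $\theta'-\theta\le|c_e|\le\|x\|_\infty$. In particular, $\|x\|_\infty\le(n-1)\|c\|_\infty$.
\item $F_c(\eps\1_S)<F_c(0)$ for $\eps=\theta'-\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $x$ is the least nonnegative minimizer, $F_c(x-\eps\1_S)>F_c(x)$ for $0<\eps\le\theta'-\theta$. Part (ii) follows from Lemma~\ref{lem:exchange} with $x'=0$ and $c'=c$.

For (i), note that $\hat f$ is affine near $x$ along the direction $\1_S$. If all arcs between $S$ and $V\setminus S$ had nonzero reduced cost, the same would hold for $F_c$. As $x$ is optimal, $F_c$ would be locally constant in this direction, a contradiction. So one of these arcs has $|c_e|=|\Delta_ex|$, which lies between $\theta'-\theta$ and $\|x\|_\infty$.
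\end{proof}

\section{A black-box solver for potentials}\label{sec:solver}

For $x\in\R^n$ put $x_0=0$. The hyperplanes $x_i-x_j=k$, for $0\le i<j\le n$ and $k\in\Z$, cut $\R^n$ into closed simplices with integer vertices. We call these \emph{cells}. For an integer $R\ge1$, the box $[0,R]^n$ is a union of cells. The following theorem is proved in Section~\ref{sec:impl}.

\begin{theorem}\label{thm:solver}
Let $F:\R^n\to\R$ be convex and affine on every cell, and let $R\ge1$ be an integer. Given a subgradient oracle, one can find an integer minimizer of $F$ over $[0,R]^n$ whose coordinate sum is smallest among all minimizers. The algorithm makes $O(n\log(2nR))$ oracle calls in the worst case and uses an expected $n^{\omega+1}\log^{O(1)}(2nR)$ operations. A deterministic version makes the same number of calls and uses $(nR)^{O(1)}$ operations.
\end{theorem}

If $c$ is integral, then $F_c$ is affine on every cell. Its least minimizer is the unique minimizer of smallest coordinate sum, so the solver returns $x(c,R)$. For real costs we obtain an approximation.

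\begin{corollary}\label{cor:approx}
Let $c\in\R^E$, let $R>0$ be real, and let $L\geq1$ be an integer. One call to Theorem~\ref{thm:solver} on the box $[0,L]^V$, and $O(n+m\log(2L))$ further operations, give a vector $z$ with $\|z-x(c,R)\|_\infty\le nR/L$.
\end{corollary}
\begin{proof}
Replace each $c_e$ by the nearest point of $[-R,R]$. Since $|\Delta_ex|\le R$ on the box, this changes $F_c$ there only by a constant. Now compute $\hat c_e=\lfloor Lc_e/R\rfloor$ by binary search, and return
\[
z=(R/L)\,x(\hat c,L)=x(R\hat c/L,R).
\]
The error bound follows from Theorem~\ref{thm:prox}.
\end{proof}

\section{The feasibility algorithm}\label{sec:feas}

To construct a feasible flow, we choose artificial costs for which $x(c)$ is decisive. Generic integer costs are exponentially large, so we use random ones instead. The usual isolation lemma~\cite{MVV87} does not apply, because a coordinate of a vertex flow can take exponentially many values. We use a translation argument, related to the wide normal cones studied in~\cite{DH16}.

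\begin{lemma}\label{lem:isolation}
Assume that the instance is feasible, and let $N=2nm$. If $c$ is uniform in $\{-N,\dots,N\}^E$, then $x(c)$ is decisive for $c$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
The \emph{pattern} of a pair $(c,x)$ with $x\ge0$ records the signs of all $x_i$, all $x_i-x_j$ and all $c^x_e$. It determines whether $x$ is decisive. It also determines the directional derivative $F_c'(x;\cdot)$ and the feasible directions at $x$ in $\R^V_+$. Now $x=x(c)$ holds if and only if every feasible direction $d$ has $F'_c(x;d)\ge0$, with equality only for $d\ge0$. So the pattern determines whether $x=x(c)$.

Fix $c\in\{-N+n,\dots,N-n\}^E$ and take generic vectors $c^k\to c$. After passing to a subsequence, all pairs $(c^k,x(c^k))$ have the same pattern $P$, which is decisive. By Theorem~\ref{thm:prox}, $x(c^k)\to x(c)$.

We build a small integer pair $(v,w)$ with pattern $P$. Let $w_i\in\{0,\dots,n-1\}$ be the number of distinct values of $x(c^k)$ below its $i$th coordinate. Let $v_e=\sigma_e-\Delta_ew$, where $\sigma_e\in\{0,\pm1\}$ is the sign that $P$ prescribes for the reduced cost of $e$. Then $\|v\|_\infty\le n$, and $v$ depends only on $P$.

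The pair $(c,x(c))$ is a limit of pairs with pattern $P$. Hence $(c+v,x(c)+w)$ has pattern $P$, and so $x(c+v)=x(c)+w$ is decisive for $c+v$. The map $c\mapsto c+v$ is injective, because its value determines $P$ and therefore $v$. Its image lies in $\{-N,\dots,N\}^E$. The probability in question is thus at least $(1-2n/(2N+1))^m\ge1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:feas}]
(i) Compute $x(0,1)$. The function $F_0$ is positively homogeneous and translation invariant. By Proposition~\ref{prop:dual}, the instance is therefore feasible if and only if $x(0,1)=0$. Otherwise $x(0,1)=\1_S$ with
\[
F_0(\1_S)=f(S)-\sum_{e\text{ entering }S}\ell_e+\sum_{e\text{ leaving }S}u_e<0,
\]
and $S$ certifies infeasibility.

In the feasible case, draw costs $c$ as in Lemma~\ref{lem:isolation}. By Lemma~\ref{lem:gap}(i) and \eqref{eq:box}, we have $x(c)=x(c,nN)$, which Theorem~\ref{thm:solver} computes with $O(n\log n)$ subgradients. Repeat until $x(c)$ is decisive, and apply Lemma~\ref{lem:decode}. The expected number of trials is at most two.

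(ii) We may take $C$ to be an integer. Compute the optimal potential $x=x(c)=x(c,nC)$ with $O(n\log(nC))$ subgradients. Let $\cB$ consist of the classes of equal $x$-value, in decreasing order. Replace $f$ by $f_\cB$, and fix each arc with $c^x_e\ne0$ at the bound prescribed in Proposition~\ref{prop:dual}(a). The feasible flows of the new instance are exactly the optimal flows of the old one, so part (i) finishes the proof.
\end{proof}

\section{The optimization algorithm}\label{sec:opt}

We now allow real costs. We maintain an ordered partition $\cB$ such that $\partial\phi\in B(f_\cB)$ for every optimal flow $\phi$. Replacing $f$ by $f_\cB$ then preserves the set of optimal flows. In Sections~\ref{sec:inner} and~\ref{sec:outer}, the notation $F_c$, $x(c)$ and the term ``optimal potential'' refer to the instance with $f_\cB$. A vector is \emph{block-constant} if it is constant on each block of $\cB$.

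\subsection{The Inner Loop}\label{sec:inner}

\begin{lemma}\label{lem:inner}
Assume that the instance is feasible and that $0$ minimizes $F_c$ among block-constant vectors. With $O(\log n)$ calls to Corollary~\ref{cor:approx} for $L=16n^3$, one can compute a refinement $\cB'$ of $\cB$ such that
\begin{enumerate}[(i)]
\item every optimal flow satisfies $\partial\phi\in B(f_{\cB'})$; and
\item if $\cB'=\cB$, then $0$ is an optimal potential.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x^*=x(c)$ and $\rho=\|x^*\|_\infty$. If $c=0$, then $x^*=0$ by Lemma~\ref{lem:gap}(i), and we return $\cB$. Otherwise, let $w_1>\dots>w_s$ be the distinct nonzero values of $|c_e|$.

\emph{Finding the scale.}
For an index $j$, put $R_j=2nw_j$. Corollary~\ref{cor:approx} gives a vector $z^j$ within distance
\[
\eta_j=\frac{nR_j}{L}=\frac{w_j}{8n}\le\frac{R_j}{8}
\]
of $x(c,R_j)$. Say that $j$ \emph{passes} if $\|z^j\|_\infty\le3R_j/4$. By \eqref{eq:box}, the index $j$ passes whenever $\rho\le nw_j$, and if $j$ passes, then $\|z^j-x^*\|_\infty\le\eta_j$. The index $1$ passes by Lemma~\ref{lem:gap}(i). Binary search finds a passing index $j$ such that $j=s$ or $j+1$ does not pass. Write $z=z^j$ and $\eta=\eta_j$.

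We claim that
\begin{equation}\label{eq:eta}
\rho>0\quad\Longrightarrow\quad\eta\le\frac{\rho}{8n}.
\end{equation}
The largest gap between consecutive values of $x^*$ has length at least $\rho/n$. By Lemma~\ref{lem:gap}(i), some index $j^*$ has $\rho/n\le w_{j^*}\le\rho$. All indices up to $j^*$ pass, so $j\ge j^*$. Hence $w_j\le\rho$, which proves \eqref{eq:eta}.

\emph{Splitting.}
Sort each block by decreasing $z$, and cut it wherever two consecutive values differ by more than $2\eta$. Let $\cB'$ be the resulting ordered partition.

Suppose that $T\subset B_k$ is the part of a block above one of these cuts. Then $x^*$ is strictly larger on $T$ than on $B_k\setminus T$. So $T=S\cap B_k$ for an upper level set $S$ of $x^*$. If $\phi$ is optimal, Proposition~\ref{prop:dual}(b) gives $\partial\phi(S)=f_\cB(S)$. This is the sum over all blocks $B$ of the inequalities $\partial\phi(S\cap B)\le f_\cB(S\cap B)$, so each of them is an equality. Thus $U_{k-1}\cup T$ is tight with respect to $f$, which proves (i).

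\emph{Progress.}
Suppose that $\rho>0$, and let $S$ be the set of nodes above the largest gap of $x^*$. By Lemma~\ref{lem:gap}(ii), $F_c(\eps\1_S)<F_c(0)$ for some $\eps>0$. Our assumption implies that $\1_S$ is not block-constant, so some block meets both $S$ and its complement. By \eqref{eq:eta}, the $z$-values on its two parts are separated by at least $\rho/n-2\eta\ge6\eta$. This block is cut, which proves (ii).
\end{proof}

\subsection{The Outer Loop}\label{sec:outer}

We arrange the hypothesis of Lemma~\ref{lem:inner} by a change of potential. For a block-constant vector $p$, the value $\pr{p}{y}$ is the same for all $y\in B(f_\cB)$. Therefore $c$ and $c^p$ have the same optimal flows, and
\[
F_c(p+x)=F_{c^p}(x)+\hat f_\cB(p)\qquad\text{for all }x .
\]
Minimizing $F_c$ over block-constant vectors is the dual of an ordinary minimum-cost flow problem. Its network is $G$ with the blocks contracted, its arc bounds are $\ell$ and $u$, and the demand at $B_k$ is $f(U_k)-f(U_{k-1})$. This problem is a relaxation of our instance and hence feasible. Orlin's strongly polynomial algorithm~\cite{Orl93} solves it in $O(m\log n\,(m+n\log n))$ operations. We take $p$ to consist of shortest path distances in the final residual network, so that its entries are signed sums of fewer than $n$ costs.

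\begin{algorithm}[htb]
\caption{\textsc{Refine}$(\cB,\ell,u,c)$}\label{alg:refine}
\KwIn{A feasible instance with function $f_\cB$.}
\KwOut{A refinement of $\cB$ that preserves the optimal flows, and a block-constant optimal potential for the refined instance.}
\While{true}{
$p\gets$ a block-constant minimizer of $F_c$, found by minimum-cost flow\;
$\cB'\gets$ the partition given by Lemma~\ref{lem:inner} for the costs $c^p$\;
\lIf{$\cB'=\cB$}{\Return{$(\cB,p)$}}
$\cB\gets\cB'$\;
}
\end{algorithm}

Algorithm~\ref{alg:refine} is correct by Lemma~\ref{lem:inner}. Every iteration except the last increases the number of blocks, so there are at most $n$ iterations.

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Run \textsc{Refine} from the partition $(V)$, and let $(\cB,p)$ be its output. Fix each arc with $c_e^p\ne0$ at the bound prescribed in Proposition~\ref{prop:dual}(a). Condition (b) holds automatically, because $p$ is block-constant. So the feasible flows of the resulting instance are exactly the optimal flows of \eqref{eq:SF}.

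Run \textsc{Refine} on this instance with the generic costs $2^1,2^2,\dots,2^m$. The potential it returns is optimal and decisive. Lemma~\ref{lem:decode} gives a feasible flow of the instance, and hence an optimal flow of \eqref{eq:SF}. An optimal potential for \eqref{eq:SF} is then obtained from Lemma~\ref{lem:cert} below.

Altogether we solve $O(n)$ minimum-cost flow problems and call Theorem~\ref{thm:solver} $O(n\log n)$ times, on boxes of side at most $16n^3$. Each call uses $O(n\log n)$ subgradients, and each subgradient takes $n$ evaluations. This gives $O(n^3\log^2n)$ evaluations. The expected number of operations is
\[
\tO\big(n(n^{\omega+1}+nm)+nm(m+n)\big)=\tO(n^{\omega+2}+nm^2).
\]
The solver is the only randomized component, and its deterministic version gives (ii).

Each iteration recomputes its costs and potentials from the cost vector passed to \textsc{Refine}. The solver keeps only rounded versions of the subgradients. Hence all numbers have polynomial size.
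\end{proof}

\subsection{Certificate of optimality}

The potential returned by \textsc{Refine} is optimal for $f_\cB$, but it need not be optimal for $f$. We recover a dual solution from the flow in the usual way.

\begin{lemma}\label{lem:cert}
Given an optimal flow $\phi$ of \eqref{eq:SF}, an optimal potential can be found with $n$ calls to Theorem~\ref{thm:solver} for $R=1$ and $O(n^3+nm)$ further operations.
\end{lemma}
\begin{proof}
Let $y=\partial\phi$. For each $v\in V$, apply the solver to $\hat f(x)-\pr{x}{y}$ with the coordinate $x_v$ fixed to $1$. The minimum is $0$, and the solver returns the smallest tight set $T_v$ containing $v$.

All upper level sets of a potential $x$ are tight if and only if $x_i\ge x_v$ for all $v\in V$ and $i\in T_v$. Condition (a) of Proposition~\ref{prop:dual} says that $c^x_e\ge0$ if $\phi_e<u_e$, and $c^x_e\le0$ if $\phi_e>\ell_e$. These $O(n^2+m)$ difference constraints are feasible by duality, and the Bellman--Ford algorithm solves them.
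\end{proof}

\section{Implementation of the solver}\label{sec:impl}

It remains to prove Theorem~\ref{thm:solver}. We need a cutting plane method that exposes its ellipsoid and accepts cuts that pass slightly off its center. We analyze such a method first, without optimizing constants.

\subsection{A cutting plane method with shallow cuts}

\begin{proposition}\label{prop:cpm}
Let $R\geq1$ be an integer, and let $x^*\in[0,R]^n$ be unknown. There is a deterministic procedure that, after $t$ cuts, presents a point $x$ and a positive definite matrix $H$ such that
\begin{enumerate}[(a)]
\item $x+\xi\in[-1,R+1]^n$ whenever $\|\xi\|_H\le1$; and
\item $\|x^*-x\|_H\le\beta:=10^9(n+t)$.
\end{enumerate}
It then accepts as its next cut any vector $a$ with
\begin{equation}\label{eq:cut}
\tfrac12\le\|a\|_1\le1,\qquad\pr{a}{x^*-x}\ge\gamma-\|a\|_{H^{-1}},
\end{equation}
where $\gamma\in(0,1]$ need not be known to it. Put $\Lambda=\log(2nR/\gamma)$. The number of cuts is $O(n\Lambda)$, and each takes $O(n^\omega\Lambda)$ operations. If the cuts have dyadic entries with $O(\Lambda)$ bits, then so do the points $x$.
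\end{proposition}

\begin{proof}
Let $\mu=10^{-8}$, $\delta=10^{-6}$ and $\lambda_0=\mu/4$. We keep a list of constraints $\pr{a_i}{x}\ge b_i$, starting with those of the box $[-1,R+1]^n$, and never delete any. At an interior point $x$ with slacks $s_i=s_i(x)$, define
\[
\bar a_i=\frac{a_i}{s_i},\qquad H=\sum_i\bar a_i\bar a_i^\top,\qquad\sigma_i=\|\bar a_i\|^2_{H^{-1}},\qquad Q=\sum_i(\sigma_i+\mu)\bar a_i\bar a_i^\top,
\]
\[
\Phi(x)=\tfrac12\log\det H-\mu\sum_i\log s_i,\qquad\lambda=\|\nabla\Phi(x)\|_{Q^{-1}}.
\]
We have $0\le\sigma_i\le1$, $\sum_i\sigma_i=n$ and $Q\succeq\mu H$. The standard formulas for the volumetric barrier~\cite{Vai96,Ans97} give
\[
\nabla\Phi=-\sum_i(\sigma_i+\mu)\bar a_i,\qquad Q\preceq\nabla^2\Phi\preceq3Q .
\]
We present only points with $\lambda\le\lambda_0$. The first is the center of the box, where $\lambda=0$. We maintain that $x^*$ is an interior point.

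\emph{Local estimates.}
For any $d$, we have $\pr{\bar a_i}{d}^2\le\|d\|_Q^2/\sigma_i$ and $\pr{\bar a_i}{d}^2\le\sigma_i\|d\|_H^2\le\sigma_i\|d\|_Q^2/\mu$. Multiplying these gives $|\pr{\bar a_i}{d}|\le100\|d\|_Q$. So if $\|d\|_Q\le10^{-3}$, every slack changes by a factor in $[0.9,1.1]$ between $x$ and $x+d$. Each $\sigma_i$ then changes by a factor of at most $(1.1/0.9)^2$, and $Q/2\preceq Q(x+d)\preceq2Q$. It follows that
\begin{equation}\label{eq:taylor}
\tfrac14\|d\|_Q^2\le\Phi(x+d)-\Phi(x)-\pr{\nabla\Phi}{d}\le3\|d\|_Q^2\qquad\text{if }\|d\|_Q\le10^{-3}.
\end{equation}
If $\lambda\le10^{-3}/4$, the lower bound shows that $\Phi(x+d)\ge\Phi(x)$ whenever $\|d\|_Q=10^{-3}$. By convexity, the minimum is attained within this radius. Hence
\begin{equation}\label{eq:gapbound}
\lambda\le10^{-3}/4\quad\Longrightarrow\quad\min\Phi\ge\Phi(x)-\lambda^2 .
\end{equation}

\emph{Properties (a) and (b).}
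If $\|\xi\|_H\le1$, then $|\pr{\bar a_i}{\xi}|\le1$ for all $i$, which gives (a). For (b), let $\tau_i=\pr{\bar a_i}{x^*-x}\ge-1$. Since $\sigma_i+\mu\le2$ and $\lambda\le\mu/4$,
\[
\sum_i(\sigma_i+\mu)\tau_i=-\pr{\nabla\Phi}{x^*-x}\le\lambda\sqrt2\,\|\tau\|_2\le\tfrac\mu2\|\tau\|_1 .
\]
Using $|\tau_i|\le\tau_i+2$, we get
\[
\mu\|\tau\|_1\le\sum_i(\sigma_i+\mu)|\tau_i|\le\tfrac\mu2\|\tau\|_1+2\big(n+\mu(2n+t)\big).
\]
Therefore $\|x^*-x\|_H=\|\tau\|_2\le\|\tau\|_1\le\beta$.

\emph{Adding a cut.}
Given $a$, choose a power of two $s$ with $\delta/4\le\|a/s\|_{H^{-1}}^2\le\delta$. Add the constraint $\pr{a}{z}\ge\pr{a}{x}-s$. By \eqref{eq:cut}, its slack at $x^*$ is at least $\gamma+s/2$.

We mark quantities after the addition by primes and give the new row the index $0$. Since $H\preceq H'\preceq(1+\delta)H$, the numbers $\eps_i=\sigma_i-\sigma_i'$ for the old rows satisfy $0\le\eps_i\le\delta\sigma_i$, and $Q'\succeq Q/(1+\delta)$. Also $\sum_i\eps_i=\sigma_0'\le\delta$. The gradient changes by $\sum_i\eps_i\bar a_i-(\sigma_0'+\mu)\bar a_0$, and
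\[
\Big\|\sum_i\eps_i\bar a_i\Big\|_{Q^{-1}}^2\le\sum_i\frac{\eps_i^2}{\sigma_i+\mu}\le\delta^2,\qquad\|\bar a_0\|_{Q^{-1}}\le\sqrt{\delta/\mu}=10 .
\]
Thus
\[
\lambda'\le\sqrt{1+\delta}\,\big(\lambda_0+\delta+10(\delta+\mu)\big)\le1.2\cdot10^{-5}.
\]
By \eqref{eq:gapbound},
\begin{equation}\label{eq:gain}
\min\Phi'\ge\Phi'(x)-(\lambda')^2\ge\min\Phi+\tfrac12\log(1+\delta/4)-\mu\log s-(\lambda')^2 .
\end{equation}

\emph{Recentering.}
While $\lambda>\lambda_0$, take a step in the direction $-Q^{-1}\nabla\Phi$ of $Q$-length $\alpha\in[\lambda_0/20,\lambda_0/10]$, using a power of two as the multiplier. Round the new point to a dyadic grid, with an error of $Q$-norm at most $\alpha/4$. By \eqref{eq:taylor}, $\Phi$ decreases by at least
\[
\tfrac34\alpha\lambda-3(5\alpha/4)^2\ge\lambda_0^2/80 .
\]
The total possible decrease is at most $(\lambda')^2$, so there are $O(1)$ steps per cut.

\emph{The number of cuts.}
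Let $\Psi=\min\Phi+\mu\sum_i\log s_i(x^*)$. Initially $\Psi\ge-2n\log(R+1)$. By \eqref{eq:gain}, each cut increases $\Psi$ by at least
\[
\tfrac12\log(1+\delta/4)-(\lambda')^2-\mu\log2\ge10^{-7}.
\]
All rows have norm at most $1$ and slack at least $\gamma$ at $x^*$. Evaluating $\Phi$ at $x^*$ therefore gives
\[
\Psi\le\tfrac12\log\det H(x^*)\le\tfrac n2\log\big((2n+t)/\gamma^2\big).
\]
Hence $t=O(n\Lambda)$.

\emph{Operations and precision.}
The matrices $H$ and $Q$, their inverses, and all $\sigma_i$ can be computed in $O((n+t)n^{\omega-1})$ operations. At a presented point, (b) gives $s_i(x)\ge s_i(x^*)/(1+\beta)\ge\gamma/(1+\beta)$. Together with (a), this places all eigenvalues of $H$ between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$. Adding a cut and recentering change $H$ by a constant factor. So grids of mesh $2^{-O(\Lambda)}$ suffice, and each rounding or choice of a power of two takes $O(\Lambda)$ operations per number.
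\end{proof}

\subsection{Proof of Theorem~\ref{thm:solver}}

Among the minimizers of $F$ over the box, take one of smallest coordinate sum. Both $F$ and the sum are affine on a cell of the box containing it, so some vertex of that cell is equally good. Fix such an integer point $x^*$ and run Proposition~\ref{prop:cpm} for it.

We maintain a partition of $\{0,1,\dots,n\}$ into \emph{classes}, initially singletons. Each index $i$ has a representative $r(i)$ in its class and a known integer offset $o_i$ with
\[
x^*_i=x^*_{r(i)}+o_i .
\]
The index $0$ always represents its class. We put $e_0=0$.

\paragraph{Merging classes}
Let $(x,H)$ be presented. For distinct representatives $r$ and $r'$, let $q=e_r-e_{r'}$. If $\|q\|_{H^{-1}}<1/(2\beta)$, then (b) gives $|\pr{q}{x^*-x}|<1/2$. In this case $\pr{q}{x^*}$ is the integer nearest to $\pr{q}{x}$. We merge the two classes, keep one of the two representatives, and update the offsets. If only one class remains, we know $x^*$ and stop.

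Otherwise, let $q_1,\dots,q_K$ be the vectors of the remaining pairs. They satisfy $w_j:=\|q_j\|_{H^{-1}}\ge1/(2\beta)$. Put
\[
\eta=\frac{1}{8\beta K(R+2)},\qquad\zeta=\frac{\eta}{8K}.
\]
We now move the query away from the hyperplanes. The deterministic part of the next lemma is Bang's argument for the plank problem~\cite{Ban51}.

\begin{lemma}\label{lem:perturb}
One can find $\xi$ with $\|\xi\|_H\le1$ such that each $\pr{q_j}{x+\xi}$ is at distance at least $2\zeta$ from $\Z$. Given $H^{-1}$, this takes an expected $n^2\log^{O(1)}(2nR)$ operations, or $(\beta R)^{O(1)}$ operations deterministically.
\end{lemma}
\begin{proof}
Let $\kappa_j=\eta/w_j^2$ and $v_j=\kappa_jH^{-1}q_j$. Then $\pr{q_j}{v_j}=\eta$ and $\|v_j\|_H=\eta/w_j\le1/(4K(R+2))$. We take $\xi=\sum_j\alpha_jv_j$ with $|\alpha_j|\le1$, so that $\|\xi\|_H\le1/(4(R+2))$. Property (a) implies $w_j\le R+2$, and hence $|\pr{q_j}{\xi}|\le1/4$.

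For the randomized version, draw the $\alpha_j$ independently and uniformly from $\{k/(2K):1\le k\le2K\}$. If all coefficients other than $\alpha_j$ are fixed, then $\pr{q_j}{x+\xi}$ runs through an arithmetic progression of step $4\zeta$ and span less than $1/2$. At most one of its $2K$ terms is at distance less than $2\zeta$ from $\Z$. So a trial succeeds with probability at least $1/2$. Computing $\xi$ takes $O(n^2)$ operations, using a single multiplication by $H^{-1}$.

For the deterministic version, use signs $\alpha_j\in\{\pm1\}$. Let $d_j\in[-1/2,1/2]$ be $\pr{q_j}{x}$ minus its nearest integer, and consider
\[
\Theta=\|\xi\|_H^2+2\sum_j\alpha_j\kappa_jd_j .
\]
Flipping $\alpha_j$ changes $\Theta$ by $4\kappa_j\big(\eta-\alpha_j(d_j+\pr{q_j}{\xi})\big)$. As long as some $j$ has $|d_j+\pr{q_j}{\xi}|<\eta/2$, flip $\alpha_j$. This increases $\Theta$ by at least $2\eta^2/(R+2)^2$. Since $|\Theta|\le1+4K\beta^2\eta$, the process stops after $(\beta R)^{O(1)}$ flips. Each $\pr{q_j}{x+\xi}$ is then at distance at least $\eta/2\ge2\zeta$ from the integer used to define $d_j$, and at least $1/4$ from all other integers.
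\end{proof}

\paragraph{A cut with margin}
Let $x'=x+\xi$.

\begin{lemma}\label{lem:margin}
With at most one oracle call, one can find $h\ne0$ such that $\pr{h}{x'-x^*}\ge\zeta\|h\|_1$.
\end{lemma}
\begin{proof}
For a vector $y$ indexed by the nonzero representatives, put $y_0=0$ and define its lift by $\bar y_i=y_{r(i)}+o_i$. Let $y$ and $y^*$ be the restrictions of $x'$ and $x^*$ to the nonzero representatives. The lift of $y^*$ is $x^*$. Our vector $h$ will be supported on the nonzero representatives, so we need $\pr{h}{y-y^*}\ge\zeta\|h\|_1$.

Suppose first that $\bar y$ is outside the box, say $\bar y_i<0$. Then $r(i)\ne0$, and Lemma~\ref{lem:perturb} gives $\bar y_i\le-2\zeta$. So $h=-e_{r(i)}$ works. Likewise, $h=e_{r(i)}$ works if $\bar y_i>R$.

Now suppose that $\bar y$ is in the box, and let $Y=\{y':\|y'-y\|_\infty\le\zeta\}$. As $y'$ ranges over $Y$, differences within a class are constant, and differences between classes do not cross an integer. So the lifts of all points of $Y$ lie in one cell of the box. In particular, the convex function $\bar F(y')=F(\bar{y'})$ is affine on $Y$.

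Query a subgradient of $F$ at $\bar y$, and let $g$ be the vector of its sums over the classes not containing $0$. Then $g$ is a subgradient of $\bar F$ at $y$, and hence the gradient of $\bar F$ on $Y$. If $g\ne0$, we take $h=g$, since
\[
\pr{g}{y^*-y}\le\bar F(y^*)-\bar F(y)\le\bar F(y-\zeta\operatorname{sign}(g))-\bar F(y)=-\zeta\|g\|_1 .
\]
If $g=0$, then every point of $Y$ minimizes $\bar F$, and its lift minimizes $F$ over the box. Let $h$ be the vector of the sizes of these classes. The coordinate sum of the lift of $y'$ is $\pr{h}{y'}$ plus a constant. By the choice of $x^*$, we get $\pr{h}{y^*}\le\pr{h}{y-\zeta\1}$, as required.
\end{proof}

\paragraph{Completing the proof}
Obtain $a$ from $-h/\|h\|_1$ by rounding each entry toward zero. As the mesh, use the largest power of two not exceeding $\zeta/(2n(R+2))$. Then $1/2\le\|a\|_1\le1$. By (a) we have $\|x'-x^*\|_\infty\le R+2$, so Lemma~\ref{lem:margin} gives $\pr{a}{x^*-x'}\ge\zeta/2$. Since $\|\xi\|_H\le1$,
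\[
\pr{a}{x^*-x}=\pr{a}{x^*-x'}+\pr{a}{\xi}\ge\zeta/2-\|a\|_{H^{-1}}.
\]
Thus $a$ satisfies \eqref{eq:cut}, and we pass it to the cutting plane method.

The first $T$ cuts satisfy \eqref{eq:cut} with a common $\gamma\geq(2(n+T)R)^{-O(1)}$. Proposition~\ref{prop:cpm} gives $T=O(n\log(2(n+T)R))$, and so $T=O(n\log(2nR))$ for every outcome of the random choices. The algorithm therefore stops within this many rounds, and it stops only when it has found $x^*$.

Each round takes an expected $n^\omega\log^{O(1)}(2nR)$ operations, or $(nR)^{O(1)}$ in the deterministic version. The stored constraints and centers have $O(\log(2nR))$ bits per entry. The query points are obtained from them by exact linear algebra and have polynomial size. This proves Theorem~\ref{thm:solver}.\qed

\end{document}
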